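\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\newtheorem{assump}{Assumption}
\renewcommand{\theassump}{\Alph{assump}}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\veps}{\varepsilon}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\wh}[1]{\widehat{#1}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\sh}{\mathsf{h}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

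\begin{document}

\title[Deterministic dynamics and Cauchy-Born thermoelasticity]
{Convergence of a deterministic atomistic dynamics to Cauchy-Born thermoelasticity in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We derive nonlinear adiabatic thermoelasticity, with the Cauchy-Born free energy, from a deterministic atomistic model at fixed positive temperature in any dimension $d\ge2$. The lattice potential is a general finite-range many-body potential. Each site also carries internal coordinates, which are reflected elastically at a suitably chosen set of thin walls of arbitrarily small area. There is no noise and no thermostat, and the interaction does not depend on the size of the system. Convergence holds as long as the continuum solution is classical and thermodynamically stable. We verify the stability condition for frame-indifferent crystals at low temperature. The main step is a proof of local equilibrium for the deterministic flow.
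\end{abstract}

\maketitle

\section{Introduction}

A method that couples an atomistic model to a continuum model presupposes that the two agree where the deformation is smooth. For static problems at zero temperature this agreement is expressed by the Cauchy-Born rule. Lu and Ming \cite{LM} combined it with a stability estimate to prove convergence of a force-based hybrid method in three dimensions. They singled out the time-dependent problem as a next step, with a G\aa rding inequality as the required form of stability.

Molecular dynamics is run at positive temperature, where the atoms do not follow any smooth deformation. The continuum model used there is thermoelasticity, with a free energy in place of the Cauchy-Born energy \cite{LiE,TLKDM}. Whether such a model follows from Newton's equations is the version for solids of a classical problem, the derivation of the Euler equations from mechanics \cite{Morrey}.

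The obstacle is consistency. One has to show that the dynamics keeps the atoms in local thermal equilibrium, so that the mean stress is determined by strain and energy. Since the work of Olla, Varadhan and Yau \cite{OVY}, this has been achieved by adding noise to the equations of motion. Braxmeier-Even and Olla \cite{EO} note that no deterministic Hamiltonian system is known to have the required ergodic property, and they list this as a major open problem.

In this work we construct deterministic systems for which local equilibrium can be proved. We start from an arbitrary lattice potential of quadratic growth. At each site we attach an internal oscillator, coupled to the local strain, whose coordinates bounce off a fixed set of walls. The dynamics is autonomous, reversible, translation invariant and of finite range. It conserves energy, momentum and phase volume. The walls have no volume and do not affect the thermodynamics. We prove that this one system converges to nonlinear thermoelasticity as the number of atoms tends to infinity.

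The walls have structure on arbitrarily small scales, and this is essential to the proof. Nothing is claimed for smooth interactions without walls.

\subsection{Lattice functions}

Let $d\ge2$, $\veps=1/n$ and $N=n^d$. Put $\TT^d=\RR^d/\ZZ^d$ and $B_\ell=\{-\ell,\dots,\ell\}^d$. Fix a range $r\ge1$ and the stencil $\mc R=B_r\setminus\{0\}$. For $y:\ZZ^d\to\RR^d$ let
\[
Dy(x)=\bigl(y(x+\rho)-y(x)\bigr)_{\rho\in\mc R},
\]
and let $\nabla y(x)$ be the matrix with columns $y(x+\be_k)-y(x)$. For a matrix $F$ we write $F\mc R=(F\rho)_{\rho\in\mc R}$. We identify $\RR^{d\times d}$ with $\RR^m$, $m=d^2$.

A \emph{configuration} is $X=(y,z,p,w)$, with positions $y(x)\in\RR^d$, internal coordinates $z(x)\in\RR^m$, and their momenta $p(x)$, $w(x)$. We take $y$ modulo constants. The space $\mc X$ of configurations carries the product topology and the shifts $T^x$. A function on $\mc X$ is \emph{local} if it depends only on $y(x)-y(0)$, $z(x)$, $p(x)$, $w(x)$ for $x$ in some $B_\ell$.

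The phase space $\mc X_n\subset\mc X$ consists of the configurations for which $y(x)-x$, $z$, $p$, $w$ are $n$-periodic. On $\mc X_n$, sums over $x$ run over one period. The entropy of a probability density on $\mc X_n$ is $S(f)=-\int f\log f$. Constants $c,C>0$ never depend on $n$.

\subsection{Atomistic model and Cauchy-Born rule}

The site potential $V$ is any $C^2$ function on $(\RR^d)^{\mc R}$ with
\begin{equation}\label{eq:V}
\abs{D^2V(g)}\le C,\qquad V(g)\ge c(1+\abs g^2).
\end{equation}
No convexity is assumed. The internal potential $U$ is a smooth function on $\RR^m$ such that $U-U_0$ is bounded with all its derivatives and $\norm{U-U_0}_{C^2}\le1/4$, where
\[
U_0(\zeta)=1+\tfrac12\abs\zeta^2+\tfrac12\Bigl(\sum_a\zeta_a\Bigr)^2 .
\]
Thus $U''$ is uniformly positive definite and all its entries are at least $3/4$. With $\zeta(x)=z(x)-\nabla y(x)$, the Hamiltonian is
\[
H=\sum_x\sh(x),\qquad
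\sh(x)=\tfrac12\abs{p(x)}^2+\tfrac12\abs{w(x)}^2+V(Dy(x))+U(\zeta(x)).
\]

A \emph{wall set} is a Borel subset $M$ of $\mathbb W=\{1,\dots,m\}\times\mathbb D\times\RR^m$, where $\mathbb D$ is the set of dyadic rationals. Its area $\abs M$ is the sum of the Lebesgue measures of its slices in $\RR^m$. The dynamics is
\begin{equation}\label{eq:dyn}
\begin{gathered}
\dot y=p,\quad\dot z=w,\quad\dot p=-\partial_yH,\quad\dot w=-\partial_zH,\\
w_a(x)\ \text{changes sign whenever}\ (a,z_a(x),\zeta(x))\in M .
\end{gathered}
\end{equation}
The second line is elastic reflection at a part of the hyperplane on which $z_a(x)$ is constant. If $\abs M<\infty$, then \eqref{eq:dyn} defines a measure-preserving flow almost everywhere (Lemma~\ref{lem:flow}). We write $\tau$ for microscopic time and $t=\veps\tau$ for macroscopic time.

To define the continuum model, let $V_\ell(y)=\sum_{x\in B_{\ell-r}}V(Dy(x))$. Let $\mc C_\ell$ be the set of $u:B_\ell\to\RR^d$ that take values in $[0,1]^d$ on $B_\ell\setminus B_{\ell-2r}$. The Cauchy-Born free energy at inverse temperature $\beta$ is $\phi/\beta$, where
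\[
\phi=\lim_{\ell\to\infty}\phi_\ell,\quad
\phi_\ell=-\frac{\log Z_\ell}{\abs{B_\ell}},\quad
Z_\ell(F,\beta)=\int_{\mc C_\ell}\exp\bigl(-\beta V_\ell(Fx+u)\bigr)\ud u .
\]
The limit exists by Lemma~\ref{lem:phi}. The other degrees of freedom add a function of $\beta$ alone:
\[
\Phi(F,\beta)=\phi(F,\beta)+\frac{d+m}2\log\frac\beta{2\pi}-\log\int\exp(-\beta U)\ud\zeta .
\]
Internal energy, stress and entropy are
\[
E=\partial_\beta\Phi,\qquad P=\beta^{-1}\partial_F\phi,\qquad s=\beta E-\Phi .
\]
In particular, $P(F,\beta)$ is determined by $V$ alone. With $F=\nabla Y$, $v=\partial_tY$ and $\mc E=E+\frac12\abs v^2$, the equations of adiabatic thermoelasticity are
\begin{equation}\label{eq:pde}
\partial_tF=\nabla v,\qquad\partial_tv=\dv P,\qquad\partial_t\mc E=\dv(P^{T}v).
\end{equation}
A \emph{classical solution} on $[0,t_0]\times\TT^d$ has $Y\in C^2$, $Y(t,\xi)-\xi$ periodic, and $0<\beta\in C^1$.

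\begin{assump}\label{ass}
The function $\phi$ is $C^3$ near the range of $(F,\beta)$. There is $c_0>0$ such that, for every $(F,\beta)$ in this range and every Lipschitz $q$ with compact support,
\begin{equation}\label{eq:qc}
\int_{\RR^d}\bigl[\phi(F+\nabla q,\beta)-\phi(F,\beta)\bigr]\ge c_0\int_{\RR^d}\abs{\nabla q}^2 .
\end{equation}
\end{assump}

This is the counterpart of phonon stability at positive temperature. It excludes phase transitions and microstructure along the solution. A classical solution then satisfies
\begin{equation}\label{eq:isentropic}
\partial_tE=P:\partial_tF,\qquad\partial_ts=0 .
\end{equation}

\subsection{Main result}

\begin{defn}\label{def:le}
Probability densities $f_n$ on $\mc X_n$ are in \emph{local equilibrium} with a profile $(Y,v,\beta)$ if $N^{-1}S(f_n)\to\int_{\TT^d}s(F,\beta)$ and, for every $J\in C(\TT^d)$,
\[
\EE\,\Bigl\lvert\frac1N\sum_xJ(\veps x)\,(\nabla y,p,\sh)(x)-\int_{\TT^d}J\,(F,v,\mc E)\Bigr\rvert\to0 .
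\]
\end{defn}

Such densities exist for the initial profile of every classical solution satisfying Assumption~\ref{ass} (Lemma~\ref{lem:data}).

\begin{theorem}[Convergence]\label{thm:main}
Let $V$ satisfy \eqref{eq:V} and let $0<\eta\le1/4$. There are a potential $U$ with $\norm{U-U_0}_{C^2}\le\eta$ and a wall set $M$ with $\abs M\le\eta$, depending only on $V$ and $\eta$, with the following property.

Let $(Y,\beta)$ be a classical solution of \eqref{eq:pde} on $[0,t_0]$ that satisfies Assumption~\ref{ass}. Let $f_n$ be in local equilibrium with it at $t=0$, and evolve $f_n$ by \eqref{eq:dyn}. Then for every $t\le t_0$, the law of $X(nt)$ is in local equilibrium with the solution at time $t$. Moreover,
\begin{multline}\label{eq:strong}
\lim_{\ell\to\infty}\limsup_{n\to\infty}\frac1N\sum_x\EE\,\Bigl\lvert
\frac1{\abs{B_\ell}}\sum_{x'\in x+B_\ell}(\nabla y,p,\sh,\abs p^2)(nt,x')\\
-\bigl(F,v,\mc E,\abs v^2+d/\beta\bigr)(t,\veps x)\Bigr\rvert=0 .
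\end{multline}
\end{theorem}

The next theorem shows that Assumption~\ref{ass} holds for crystals, including deformations with large rotations. Let $W_{\rm CB}(F)=V(F\mc R)$.

\begin{theorem}[Low temperature]\label{thm:low}
Suppose in addition that $V$ is smooth, with bounded derivatives of every order $\ge2$. Suppose that $V(Rg)=V(g)$ for $R\in SO(d)$ and that
\[
V(g)-V(\mc R)\ge c\dist^2(g,SO(d)\mc R).
\]
Then there are $\delta_0,\beta_0>0$ such that, on the set where $\dist(F,SO(d))<\delta_0$ and $\beta>\beta_0$, the function $\phi$ is smooth, \eqref{eq:qc} holds uniformly, and $\abs{P-DW_{\rm CB}(F)}\le C/\beta$.
\end{theorem}

\begin{remark}
In this region one can solve $s(F,\beta)=s(0,\xi)$ for $\beta$. Then \eqref{eq:pde} becomes a second-order hyperbolic system for $Y$, strongly elliptic in space by \eqref{eq:qc}. Smooth data therefore have classical solutions for a positive time \cite{HKM}. The temperature stays fixed as $n\to\infty$.
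\end{remark}

\begin{remark}
We find $U$ and $M$ by a random construction, but they are then fixed for all sizes, all solutions and all initial data. The only random object in Theorem~\ref{thm:main} is the initial state. The theorem gives no rate and does not cover shocks. It justifies the continuum model of a dynamic hybrid method for this class of crystals; the coupling interface is not analyzed here.
\end{remark}

The proof combines consistency with stability. Section~\ref{sec:walls} constructs $U$ and $M$ and contains the main new argument. Consistency is proved in Section~\ref{sec:cons} and stability in Section~\ref{sec:stab}. Theorem~\ref{thm:main} is proved in Section~\ref{sec:conv} and Theorem~\ref{thm:low} in Section~\ref{sec:low}.

\subsection{Related works}

After \cite{LM}, the static analysis of hybrid methods was extended to planar sharp interfaces \cite{LM2} and to defects \cite{LOSV}. The dynamic Cauchy-Born rule is justified in \cite{EM,OT,Braun}, for initial data that carry no thermal energy in the limit.

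At positive temperature, Euler equations were derived with conservative noise for gases \cite{OVY} and for anharmonic chains \cite{EO}. Deterministic results are known for hard rods, which are integrable \cite{BDS}, and for a disordered harmonic chain, where the limit is linear \cite{BHO}. For hard spheres, \cite{DHM} reaches the fluid equations through the Boltzmann equation, so the gas becomes dilute in the limit. We know of no earlier derivation of nonlinear Euler-type equations from a fixed, non-integrable, deterministic interaction at fixed density and temperature.

Several ingredients are borrowed. A particle that never meets the same small scatterer twice moves like a Markov process; this is Gallavotti's argument for the Lorentz gas \cite{Gal}. Obtaining ergodic behavior through modifications on ever finer scales is in the spirit of \cite{OU,AK}. We use forward and backward martingales as in \cite{LZ}, and a superexponential estimate in equilibrium as in \cite{KOV}. The passage from symmetries of the momenta to Gibbs measures follows the ideas of \cite{FFL,OVY}.

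The macroscopic part is the relative entropy method \cite{Yau,OVY}. We combine it with gluing estimates like those of \cite{KL}, and with a G\aa rding inequality like those of \cite{Daf,KS,GKV}. Theorem~\ref{thm:low} rests on the renormalization group theorem of \cite{ABKM}, and uses null Lagrangians as in \cite{CDKM,ABKM}.

\section{Construction of the interaction}\label{sec:walls}

\subsection{The flow}

For $\alpha=(x,a)$ write $z_\alpha=z_a(x)$ and $w_\alpha=w_a(x)$, and let $R_\alpha$ change the sign of $w_\alpha$. Let $\Sigma\subset\mc X_n$ be the union of the hyperplanes $\{z_\alpha=h\}$, $h\in\mathbb D$. It carries the flux measure $\mu=\abs{w_\alpha}\ud S$. The \emph{label} of a point on such a hyperplane is $(a,h,\zeta(x))\in\mathbb W$.

\begin{lemma}\label{lem:flow}
If $\abs M<\infty$, almost every trajectory of \eqref{eq:dyn} exists for all times and has finitely many reflections in bounded time. The flow preserves $H$ and Lebesgue measure. For Borel $A\subset\Sigma$,
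\begin{equation}\label{eq:flux}
\int_{\mc X_n}\#\{\tau\in[0,\tau_0]:X(\tau-)\in A\}\ud X(0)=\tau_0\,\mu(A).
\end{equation}
\end{lemma}

\begin{proof}
This is the usual construction of a billiard flow. Sublevel sets of $H$ are compact, so within each of them the set $\Sigma_M$ of points with label in $M$ has finite $\mu$-measure. The smooth flow satisfies \eqref{eq:flux}. Hence its first return time to $\Sigma_M$ is positive almost everywhere, and the return map preserves $\mu$. So does the reflection. By Poincar\'e recurrence, the sum of the successive flight times diverges almost everywhere. The flow is thus a suspension over a $\mu$-preserving map, together with the smooth flow on the trajectories that miss $\Sigma_M$. The claims follow.
\end{proof}

\subsection{Absence of recurrences}

Fix $n$ and $j$. An \emph{event} is a time at which some $z_\alpha$ lies in $2^{-j}\ZZ$. A word $(\kappa_1,\dots,\kappa_K)\in\{0,1\}^K$ and an initial state determine a \emph{branch}: follow the smooth flow, reflect at the $i$th event if $\kappa_i=1$, and stop at the $K$th event.

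\begin{lemma}\label{lem:nonrec}
There is $U$ with $\norm{U-U_0}_{C^2}\le\eta$ such that the following holds for all $n$, $j$ and almost every initial state. Along every branch, the curves $\tau\mapsto\zeta(\tau,x)$, with $x$ in one period, are injective and pairwise disjoint.
\end{lemma}

\begin{proof}
Choose $W_k\in C_c^\infty(\RR^m)$ whose span is $C^1$-dense in $C^\infty_c(\RR^m)$, with $\sum_k\norm{W_k}_{C^{k+2}}\le\eta$. Let $U=U_0+\sum_k\lambda_kW_k$, with $\lambda_k$ independent and uniform on $(-1,1)$. It suffices to fix $n$, $j$ and a word, and to prove the claim for almost every pair $(X(0),\lambda)$.

The smooth flow preserves volume and the reflections preserve $\mu$. Hence, for each $\lambda$, almost every branch avoids any given linear submanifold of codimension at least two. We may therefore assume that the branch is \emph{regular}, in the following sense:
\begin{itemize}
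\item its events are transversal and involve one coordinate at a time;
\item $\zeta(\tau,x)\ne\zeta(\tau,x')$ for $x\ne x'$;
\item $\dot\zeta(\tau\pm,x)$ always has at least two nonzero components.
\end{itemize}
A reflection changes only one component of $\dot\zeta(x)$, so the curves are locally injective.

Suppose the claim fails on a regular branch. Then there is a first time $\tau_*$ at which $\zeta(\tau_*,x)=\zeta(\tau',x')$ for some $x,x'$ and some $\tau'<\tau_*$. Consider the two smooth flights that lead up to $\tau_*$ and contain $\tau'$, extended slightly in time. They define a map
\[
G(\lambda,\tau_1,\tau_2)=\zeta(\tau_1,x)-\zeta(\tau_2,x')
\]
near $(\lambda,\tau_*,\tau')$, which is $C^1$ in the two times and in any finite set of the $\lambda_k$. We claim that $\partial_\lambda G$ has rank at least $3$.

Take $\tau_1\in(\tau',\tau_*)$ inside the last flight and close to $\tau_*$. Choose it so that $\zeta_1=\zeta(\tau_1,x)$ is not an endpoint $\zeta(\tau_*,x'')$ of any curve. By the minimality of $\tau_*$, the curves visit $\zeta_1$ exactly once during $[0,\tau_*]$. Let $\varphi\ge0$ be a smooth bump function with $\varphi(0)>0$. For $b\perp\dot\zeta(\tau_1,x)$, perturb $U$ in the direction
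\[
W(\zeta)=\delta^{-1}\,b\cdot(\zeta-\zeta_1)\,\varphi\bigl((\zeta-\zeta_1)/\delta\bigr).
\]
Along the curve, $b\cdot(\zeta-\zeta_1)=O(\delta^2)$ on the support of $W$. As $\delta\to0$, the force therefore tends to an impulse $-c_1L_x^Tb$ at time $\tau_1$. Here $c_1>0$ does not depend on $b$, and $L_x$ is the linear map $(y,z)\mapsto\zeta(x)$.

The impulse does not affect $\zeta(\tau',x')$. In the linearized equations it changes $\zeta(\tau_*,x)$ by
\[
-c_1(\tau_*-\tau_1)\bigl(L_xL_x^Tb+O(\tau_*-\tau_1)\abs b\bigr).
\]
Since $L_xL_x^T\ge\Id$, these vectors span a space of dimension $m-1\ge3$. The derivative of $G$ depends continuously on $W\in C^1$, so three of the $W_k$ also give rank $3$.

Now fix $X(0)$ and all parameters except these three. The zeros of $G$ at which the rank is $3$ lie in $C^1$ surfaces of dimension $2$ in $\RR^3\times\RR^2$. Their projection to $\RR^3$ is a null set. There are countably many choices of sites, flights and triples, so Fubini's theorem completes the proof.
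\end{proof}

We fix this $U$ from now on.

\subsection{The walls}

Let $\chi_i$ be the $2^{-i}$-periodic function with $\chi_i(h)=h-2^{-i-1}$ for $0<h<2^{-i}$. For each $\ell\ge1$, choose a countable $C^1$-dense set of smooth compactly supported functions of the variables in $B_\ell$. With $\psi$ running over these sets, consider the countable family of test functions
\begin{equation}\label{eq:tests}
\Psi=\psi\qquad\text{and}\qquad
\Psi=\chi_i(z_a(0))\,w_a(0)\,(\psi-\psi\circ R_{(0,a)}).
\end{equation}
Put
\[
\Lambda_j=\{1,\dots,m\}\times\bigl(2^{-j}\ZZ\cap[-j,j]\bigr)\times[-j,j)^m\subset\mathbb W .
\]

Suppose that $z_\alpha$ reaches a dyadic value with incoming state $X$. Then $\sum_x\Psi(T^xX)$ jumps by an amount $\psi^1(X)$ if there is a reflection, and by $\psi^0(X)$ if there is none. For $j$ large depending on $\Psi$, and $n$ larger than the range of $\Psi$,
\begin{equation}\label{eq:jumps}
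\begin{gathered}
\psi^\kappa\circ R_\alpha=-\psi^\kappa,\qquad\abs{\psi^\kappa}\le j\min(1,\abs{w_\alpha})\qquad(\kappa=0,1),\\
\psi^0=0\ \text{unless the label is in }\Lambda_j .
\end{gathered}
\end{equation}
Indeed, $\psi^1$ is a finite sum of terms $\Psi(T^xR_\alpha X)-\Psi(T^xX)$. If the factor $\chi_i$ in such a term is evaluated at $z_\alpha$, the term vanishes, because $z_\alpha$ stays on one side of the hyperplane and the other factor is even in $w_\alpha$. The jump $\psi^0$ comes only from $\chi_i$, and is a translate of $-2^{-i}\abs{w_a(0)}(\psi-\psi\circ R_{(0,a)})$.

List the test functions as $\Psi_1,\Psi_2,\dots$, inserting zeros so that $\Psi_k$ satisfies \eqref{eq:jumps} for all $j\ge k$. Let $\mc J(\Psi,\tau)$ be the sum of the jumps during $[0,\tau]$. Let $\nu_n$ be the probability measure on $\mc X_n$ proportional to $\exp(-H)\ud X$.

\begin{prop}\label{prop:walls}
There are a wall set $M$ with $\abs M\le\eta$ and integers $j=j(n)\to\infty$ such that, for all large $n$, the set
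\[
\mc B_n=\Bigl\{X(0):\ H\le jN,\ \max_{k,t\in\{1,\dots,j\}}\abs{\mc J(\Psi_k,nt)}>nN/j\Bigr\}
\]
satisfies $\nu_n(\mc B_n)\le\exp(-jN)$.
\end{prop}

\begin{proof}
\emph{Step 1: a bound on the events.} In this proof an event is a time at which some $z_\alpha$ lies in $2^{-j-1}\ZZ$. Suppose that reflections occur only at events, and that $H\le jN$. The function
\[
\Xi=-2^{j+2}\sum_\alpha\chi_{j+1}(z_\alpha)w_\alpha
\]
increases by exactly $2\abs{w_\alpha}$ at an event, whether or not there is a reflection. Moreover $\abs\Xi\le CjN$, and $\abs{\dot\Xi}\le C2^jjN$ between events. Let $w_i$ be the momentum involved in the $i$th event. Summing over the events in $[0,nj]$ gives
\begin{equation}\label{eq:virial}
\sum_i\abs{w_i}\le K_jnN,\qquad K_j=C2^jj^2 .
\end{equation}
This bound does not depend on the walls.

\emph{Step 2: parameters.} Divide each slice of $\Lambda_j$ into cubes of side $\delta_j$. Let $M_j$ contain each cube with probability $\gamma_j$, independently for all cubes and all $j$. Let $M$ be the set of points that lie in a finite, odd number of the $M_j$.

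By \eqref{eq:flux}, the $\nu_n$-expected number of times in $[0,ni]$ at which a trajectory has a label in $\Lambda_i$ is a finite number $C(n,i)$, independent of the walls. We choose $\gamma_1,n_1,\gamma_2,n_2,\dots$ in this order. Take $\gamma_j\in(0,1/4]$ so small that $\gamma_j\abs{\Lambda_j}\le2^{-j-1}\eta$ and, if $j\ge2$,
\begin{equation}\label{eq:gamma}
3j^2K_{j-1}\gamma_j\le1,\qquad
\gamma_jC(n,j)\le2^{-j}\exp(-3jN)\quad\text{for }n\le n_{j-1}.
\end{equation}
Take $n_j>n_{j-1}$ larger than $54j^5K_j\gamma_j^{-2}$ and than the ranges of $\Psi_1,\dots,\Psi_j$. Set $j(n)=j$ for $n_j<n\le n_{j+1}$.

Finally, choose $\delta_j\le\delta_{j-1}$, with $1/\delta_j$ an integer, to have the following property for all $n\le n_{j+1}$ and all wall sets contained in $\Lambda_{j+1}$:
\begin{equation}\label{eq:fresh}
\nu_n\bigl(\text{two events in $[0,nj]$ have $\zeta$-labels within }\sqrt m\,\delta_j\bigr)\le\exp(-3jN).
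\end{equation}
This is possible. By \eqref{eq:flux} there is $K$, independent of the walls, such that more than $K$ events occur with probability at most $\frac12\exp(-3jN)$. Otherwise the trajectory follows one of $2^K$ branches. By Lemma~\ref{lem:nonrec}, the least distance between two labels on one of these branches is almost surely positive.

\emph{Step 3: two martingales.} Fix $n$ and $j=j(n)$, and let $X(0)$ have law $\nu_n$, independently of the walls. Let $M'=M_1\triangle\cdots\triangle M_{j+1}$. By \eqref{eq:gamma}, the trajectories for $M$ and $M'$ agree on $[0,nj]$ except with probability $\exp(-3jN)$. We therefore work with $M'$, and we condition on $M_1,\dots,M_{j-1}$.

The conditional probability that a given label belongs to $M'$ is a function $\bar\kappa$ of the label, and
\[
\gamma_j\le\bar\kappa\le1-\gamma_j\ \text{ on }\Lambda_j,\qquad
\bar\kappa\le\gamma_{j+1}\ \text{ off }\Lambda_j .
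\]
Let $X_i^\pm$ be the states just after and just before the $i$th event. Let $\kappa_i\in\{0,1\}$ indicate a reflection, and let $\bar\kappa_i$ be the value of $\bar\kappa$ at the label of the event.

Follow the trajectory, revealing the status of a cube only when the trajectory meets it. Stop just before the first event whose $\zeta$-label is within $\sqrt m\,\delta_j$ of an earlier one. Until then each event meets new cubes, so $\kappa_i$ is Bernoulli with mean $\bar\kappa_i$ given the past. Hence, for any bounded function $g^-$, the stopped sums of $(\kappa_i-\bar\kappa_i)g^-(X_i^-)$ form a martingale.

For every wall set the flow preserves $\nu_n$. Therefore $X(nt)$ also has law $\nu_n$ and is independent of the walls. Running backwards from $X(nt)$, we obtain in the same way a martingale from the terms $(\kappa_i-\bar\kappa_i)g^+(X_i^+)$. Outside the exceptional set in \eqref{eq:fresh}, neither martingale is stopped early.

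\emph{Step 4: decomposition of the jumps.} Fix $k,t\le j$ and put $\bar\psi=(1-\bar\kappa)\psi^0+\bar\kappa\psi^1$. Then
\[
\mc J(\Psi_k,nt)=\sum_i(\kappa_i-\bar\kappa_i)(\psi^1-\psi^0)(X_i^-)+\sum_i\bar\psi(X_i^-).
\]
Suppose $H\le jN$. By \eqref{eq:jumps}, \eqref{eq:virial} and \eqref{eq:gamma}, the events with labels outside $\Lambda_j$ contribute at most $j\gamma_{j+1}K_jnN\le nN/(3j)$ to the last sum.

For the other events, oddness gives $\bar\psi(X_i^+)=(1-2\kappa_i)\bar\psi(X_i^-)$. Checking the two values of $\kappa_i$, we find
\[
\bar\psi(X_i^-)=-(\kappa_i-\bar\kappa_i)\,
\frac{\bar\psi(X_i^+)+(1-2\bar\kappa_i)\bar\psi(X_i^-)}{2\bar\kappa_i(1-\bar\kappa_i)} .
\]
Up to an error $nN/(3j)$, the quantity $\mc J$ is thus the sum of a forward and a backward martingale as in Step 3, with $\abs{g^\pm}\le2j\gamma_j^{-1}\min(1,\abs{w_i})$. By \eqref{eq:virial},
\[
\sum_ig^\pm(X_i^\pm)^2\le4j^2\gamma_j^{-2}K_jnN .
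\]
The Azuma-Hoeffding inequality bounds the probability that this holds and that one given martingale exceeds $nN/(3j)$ in absolute value by
\[
2\exp\Bigl(-\frac{\gamma_j^2nN}{18j^4K_j}\Bigr)\le2\exp(-3jN).
\]

\emph{Step 5: conclusion.} We have shown that the mean of $\nu_n(\mc B_n)$ over the walls is at most $(4j^2+2)\exp(-3jN)$. By Markov's inequality and the Borel-Cantelli lemma, almost every $M$ satisfies $\nu_n(\mc B_n)\le\exp(-jN)$ for all large $n$. The mean of $\abs M$ is at most $\eta/2$, so some such $M$ has $\abs M\le\eta$.
\end{proof}

We fix this $M$ from now on.

\section{Consistency}\label{sec:cons}

\subsection{Estimates for the free energy}

\begin{lemma}\label{lem:phi}
The limit $\phi$ exists and is concave in $\beta$. For $\beta,\beta'$ in a compact subset of $(0,\infty)$ and $\abs{F-F'}\le1$,
\begin{gather*}
c\abs F^2-C\le\phi(F,\beta)\le C(1+\abs F^2),\\
\abs{\phi(F,\beta)-\phi(F',\beta')}\le C(1+\abs F^2)\bigl(\abs{F-F'}+\abs{\beta-\beta'}\bigr).
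\end{gather*}
The same bounds hold for $\phi_\ell$, uniformly for large $\ell$.
\end{lemma}

\begin{proof}
Restricting $u$ to $[0,1]^d$ everywhere gives the upper bound. For $y=Fx+u$ with $u\in\mc C_\ell$, the average of $\nabla y$ over $B_{\ell-r}$ is $F+O(1/\ell)$. Hence
\[
V_\ell(y)\ge c\abs{B_\ell}\abs F^2+c\sum_{x\in B_{\ell-2r}}\abs{y(x+\be_1)-y(x)}^2 .
\]
Integrating in these differences gives the lower bound.

Tile a large box $B_{\ell'}$ with translates of $B_\ell$, and restrict $u$ to $[0,1]^d$ on their boundary layers and on the remaining sites. This gives $\limsup_{\ell'}\phi_{\ell'}\le\phi_\ell+C(1+\abs F^2)/\ell$, so the limit exists.

Concavity follows from H\"older's inequality, and it yields the Lipschitz bound in $\beta$. By \eqref{eq:V}, $V(g+A\mc R)\le(1+C\abs A)V(g)$ for $\abs A\le1$. So $\phi_\ell(F+A,\beta)\le\phi_\ell(F,(1+C\abs A)\beta)$, which yields the bound in $F$.
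\end{proof}

For $y:B_\ell\to\RR^d$ write $y=Fx+\bar y+u$, with $u$ of mean zero. For $4r\le k\le\ell/4$ define
\[
\Gamma_{\ell,k}(y,F)=\sum_{\substack{x,x'\in B_\ell\setminus B_{\ell-2k}\\ \abs{x-x'}=1}}\abs{u(x)-u(x')}^2+k^{-2}\sum_{x\in B_\ell}\abs{u(x)}^2 .
\]

\begin{lemma}\label{lem:glue}
There is $C_0$ such that, with $C_1=C_0\beta(1+\abs F^2)$,
\begin{align}
\int\exp\bigl(-\beta V_\ell-\beta C_0\Gamma_{\ell,k}\bigr)\ud y&\le\exp(C_1k\ell^{d-1})\,Z_{\ell+k}(F,\beta),\label{eq:out}\\
\int\exp(-\beta V_\ell)\prod_{x\in B_{\ell-2r}}\ud y(x)&\ge\exp\bigl(-\beta C_0\Gamma_{\ell,k}(y,F)-C_1k\ell^{d-1}\bigr)Z_{\ell-k}(F,\beta).\label{eq:in}
\end{align}
The first integral is over $y$ modulo constants. In the second, $y$ is any given field, and its values outside $B_{\ell-2r}$ are held fixed.
\end{lemma}

\begin{proof}
For \eqref{eq:out}, represent the quotient by the condition $\bar y\in[0,1]^d$. Let $x^*$ be the coordinatewise reflection of $x\in B_{\ell+k}$ into $B_\ell$. Let $\chi$ equal $1$ on $B_\ell$ and $0$ outside $B_{\ell+k-2r}$, with differences at most $2/k$. Extend $y$ by
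\[
y(x)=Fx+\chi(x)\bigl(\bar y+u(x^*)\bigr)+o(x),\qquad o(x)\in[0,1]^d .
\]
The map from $(y,o)$ to the extension is injective, has unit Jacobian, and has range in $Fx+\mc C_{\ell+k}$. Since $V\le C(1+\abs g^2)$, the added energy is at most $C\Gamma_{\ell,k}+C(1+\abs F^2)k\ell^{d-1}$.

For \eqref{eq:in}, let $\chi$ vanish on $B_{\ell-k}$ and equal $1$ outside $B_{\ell-2r}$. Restrict the integral to fields that belong to $Fx+\bar y+\mc C_{\ell-k}$ on $B_{\ell-k}$, and that equal $Fx+\bar y+\chi u+o$ on $B_{\ell-2r}\setminus B_{\ell-k}$. The stencils not contained in $B_{\ell-k}$ satisfy the same energy bound.
\end{proof}

Consider a shift-invariant measure on $\mc X$ with finite second moments. For an integrable local function $\psi$, let $\wh\psi$ be the limit of its averages over $B_\ell$, which exists almost everywhere and in $L^1$. Such a limit is not affected by changes at finitely many sites. Put $\wh F=\wh{\nabla y}$.

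\begin{lemma}\label{lem:erg}
Let $0<\delta<1/4$ and $k=\lfloor\delta\ell\rfloor$. Up to a term that tends to zero in $L^1$ as $\ell\to\infty$,
\[
\abs{B_\ell}^{-1}\Gamma_{\ell,k}(y,F)\le C\delta\,\wh{\abs{\nabla y-F}^2}+C\delta^{-2}\abs{\wh F-F}^2 .
\]
\end{lemma}

\begin{proof}
The sum over the layer is handled by the ergodic theorem. For the other sum, it suffices to show that the mean square oscillation of $u=y-\wh Fx$ on $B_\ell$ is $o(\ell^2)$. Let $u^i$ be the average of the translates of $u$ by $B_i$. Then $\EE\abs{u-u^i}^2\le Ci^2$, and $\EE\abs{\nabla u^i}^2\to0$ as $i\to\infty$. Apply the Poincar\'e inequality to $u^i$, and let first $\ell$ and then $i$ tend to infinity.
\end{proof}

\subsection{Local limits}

Let the initial densities satisfy
\begin{equation}\label{eq:apriori}
\EE H\le CN,\qquad S(f_n)\ge-CN .
\end{equation}
Both quantities are conserved. Let $\varpi$ be either Lebesgue measure on an interval $[0,t]$ or a point mass. Define measures on $[0,\infty)\times\TT^d\times\mc X$ by
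\[
\int\psi\ud Q_n=\int\frac1N\sum_x\EE\,\psi\bigl(t,\veps x,T^xX(nt)\bigr)\,\varpi(\mathrm dt).
\]
They are tight. A subsequential limit $Q$ is called a \emph{local limit}. It has finite second moments and is invariant under shifts of the last variable. Passing to a further subsequence, we define the energy defect
\[
\mathfrak d=\lim\int\sh(0)\ud Q_n-\int\sh(0)\ud Q\ge0 .
\]
Let $\psi$ be continuous and local, with $\abs\psi\le C+\sum_xa_x\sh(x)$ and $a_x\ge0$. Fatou's lemma, applied to $C+\sum_xa_x\sh(x)\pm\psi$, gives
\begin{equation}\label{eq:defect}
\limsup\Bigl\lvert\int\psi\ud Q_n-\int\psi\ud Q\Bigr\rvert\le\mathfrak d\sum_xa_x .
\end{equation}
In particular, integrals of functions of linear growth converge.

Write $\mathsf V(Dy,z)=V(Dy)+U(z-\nabla y)$, and let $\partial_\rho$ be the derivative in the $\rho$th component of $Dy$. The microscopic stress and energy flux at the origin are
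\[
\mathsf P=\sum_\rho\partial_\rho\mathsf V\otimes\rho,\qquad
\mathsf j=\sum_\rho\bigl(\partial_\rho\mathsf V\cdot p(\rho)\bigr)\rho .
\]
We set
\[
\wh v=\wh p,\qquad\wh\theta=\frac1d\bigl(\wh{\abs p^2}-\abs{\wh v}^2\bigr),\qquad
\wh E=\wh\sh-\tfrac12\abs{\wh v}^2,\qquad\wh P=\wh{\mathsf P}.
\]

\subsection{Local equilibrium}

The next result holds for all data satisfying \eqref{eq:apriori}, and it does not use Assumption~\ref{ass}.

\begin{prop}[Consistency of the Cauchy-Born rule]\label{prop:cons}
Let $\varpi$ be Lebesgue measure on $[0,t]$. Then $Q$-almost everywhere $\wh{\mathsf j}=\wh P^T\wh v$, and
\begin{equation}\label{eq:eos}
\wh E=E(\wh F,1/\wh\theta),\qquad\wh P=P(\wh F,1/\wh\theta)
\end{equation}
whenever $\wh\theta>0$ and $\phi$ is differentiable at $(\wh F,1/\wh\theta)$.
\end{prop}

\begin{proof}
The statement concerns only the marginal of $Q$ on $\mc X$, which increases with $t$. We may therefore assume that $t$ is an integer. Let $\EE_Q$ denote expectation for the normalized marginal.

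Index all position coordinates of $(y,z)$ by $\iota$, with momenta $p_\iota$. Let $\mc V$ be the formal total potential energy, and denote its derivatives by subscripts. The generator of the smooth flow is
\[
\mc A=\sum_\iota\mc A_\iota,\qquad\mc A_\iota=p_\iota\partial_\iota-\mc V_\iota\,\partial_{p_\iota}.
\]

\emph{Step 1: $Q$ is invariant under $\mc A$ and under every $R_\alpha$.} The relative entropy of $f_n$ with respect to $\nu_n$ is at most $CN$ by \eqref{eq:apriori}. The entropy inequality and Proposition~\ref{prop:walls} show that $\mc B_n$ has probability at most $C/j(n)$ under $f_n$. By Markov's inequality, so does $\{H>j(n)N\}$. Hence $\mc J(\Psi,nt)/(nN)\to0$ in probability for every $\Psi$ in \eqref{eq:tests}.

Since $\Psi$ is bounded,
\[
\frac1{nN}\int_0^{nt}\sum_x(\mc A\Psi)(T^xX(\tau))\ud\tau=-\frac{\mc J(\Psi,nt)}{nN}+O(1/n),
\]
where $\mc A\Psi$ is computed away from the jumps. The left side is bounded by $C(1+H/N)^{1/2}$. It therefore tends to zero in mean, and $\int\mc A\Psi\ud Q_n\to0$.

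The first family in \eqref{eq:tests} gives $\EE_Q\mc A\psi=0$. By cutoff and mollification, this extends to all local $C^1$ functions that grow at most linearly together with their first derivatives.

For the second family, $\chi_i'=1$ and $\abs{\chi_i}\le2^{-i}$, so that
\[
\EE_Q\bigl[w_a(0)^2(\psi-\psi\circ R_{(0,a)})\bigr]=O(2^{-i}).
\]
Let $i\to\infty$. The measure $w_\alpha^2Q$ is thus invariant under $R_\alpha$, and hence so is $Q$.

\emph{Step 2: $Q$ is invariant under rotations of the momenta.} Call a vector field $\mc Y$ invariant if $\EE_Q\mc Y\psi=0$ for all smooth local $\psi$ that are compactly supported in their variables. For the fields below, the extension in Step 1 shows that brackets of invariant fields are invariant. So are their conjugates by $R_\alpha$.

Since $R_\alpha\mc AR_\alpha=\mc A-2\mc A_\alpha$, the field $\mc A_\alpha$ is invariant for every internal coordinate $\alpha$. Therefore so is
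\[
[\mc A,\mc A_\alpha]=\sum_\iota\mc V_{\alpha\iota}\,(p_\alpha\partial_{p_\iota}-p_\iota\partial_{p_\alpha}).
\]
Write $u\wedge u'$ for the generator of rotations of the momenta in the plane of $u$ and $u'$. For $\alpha=(x,a)$, the last field is
\[
\be_\alpha\wedge L_x^TU''(\zeta(x))\be_a .
\]
Invariant fields that act only on the momenta may be multiplied by local functions of the positions that are bounded with bounded derivatives.

Conjugate by $R_{(x,b)}$, $b\ne a$, subtract, and divide by $U''_{ab}\ge3/4$. This shows that $\be_{(x,a)}\wedge\be_{(x,b)}$ is invariant. Taking brackets with these fields, we find that $\be_{(x,1)}\wedge L_x^TU''\be_a$ is invariant for every $a$. Since $U''$ is uniformly invertible, $\be_{(x,1)}\wedge L_x^Tb$ is invariant for all $b\in\RR^m$.

Let $\mc E_x$ be the space of momenta spanned by the $\be_{(x,a)}$ and the range of $L_x^T$. The fields just obtained generate $\mathfrak{so}(\mc E_x)$. Together with the flips, they show that $Q$ is invariant under $O(\mc E_x)$, acting with the positions fixed.

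This group contains all orthogonal maps of $p(x+\be_k)-p(x)$ that keep $p(x+\be_k)+p(x)$ fixed. In particular, $Q$ is invariant under finite permutations of the $p(x)$. The group also exchanges $w_{(x,a)}$ with any component of $(p(x+\be_1)-p(x))/\sqrt2$.

Let $G$ be bounded and measurable. Suppose that $G$ is unaffected by finitely many changes of the $w(x)$, and of the $p(x)$ with $x$ outside a finite set $\mc F$. It may depend on the positions in any way. For distinct $x,x'\notin\mc F$ we obtain
\begin{equation}\label{eq:moments}
\begin{gathered}
\EE_Q\bigl[(p(x)-p(x'))\otimes(p(x)-p(x'))\,G\bigr]=2\,\EE_Q[\wh\theta G]\,\Id,\\
\EE_Q[w_{(x,a)}^2G]=\EE_Q[\wh\theta G]\qquad\text{if also }x+\be_1\notin\mc F .
\end{gathered}
\end{equation}
Indeed, rotations reduce both left sides to $\EE_Q[\abs{p(x)-p(x')}^2G]$. By permutation invariance, this may be averaged over all pairs in a large box.

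Now take for $G$ a function of ergodic averages. Then \eqref{eq:moments} gives $\wh{w_a^2}=\wh\theta$. In $\EE_Q[\mathsf j\,G]$ we may replace $p(\rho)$ by any $p(x)$, and hence by $\wh v$. This gives $\wh{\mathsf j}=\wh P^T\wh v$.

\emph{Step 3: the positions have a Gibbs distribution.} Let $\psi$ be a smooth compactly supported local function of the positions. Let $G$ be a smooth compactly supported function of finitely many $p(x'')$ at distant sites. We claim that, for every position coordinate $\iota$,
\begin{equation}\label{eq:kms}
\EE_Q\bigl[G\,(\wh\theta\,\partial_\iota\psi-\mc V_\iota\psi)\bigr]=0 .
\end{equation}
For an internal coordinate $\alpha$, apply $\mc A_\alpha$ to $w_\alpha\psi G$ and use \eqref{eq:moments}.

For $\iota=(x,k)$, the $k$th component of $y(x)$, apply $\mc A$ to $(p_k(x)-p_k(x'))\psi G$, where neither $\psi$ nor $G$ involves $x'$. Terms that are odd under the exchange of $p(x)$ and $p(x')$ have mean zero. By \eqref{eq:moments}, what remains is
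\[
\EE_Q\bigl[G(\wh\theta\,\partial_\iota\psi-\mc V_\iota\psi)\bigr]=-\EE_Q\bigl[G\psi\,\mc V_{(x',k)}\bigr].
\]
The force is a discrete divergence, so the average of the right side over $x'$ in a large box tends to zero. This proves \eqref{eq:kms}.

By a monotone class argument, $G$ may be any bounded function of $\wh\theta$. Being linear in the direction of differentiation, \eqref{eq:kms} also holds in the coordinates $(y,\zeta)$, in which $\mc V=\sum V(Dy)+\sum U(\zeta)$.

Condition on $\wh\theta>0$ and on all of these coordinates but finitely many, and put $\wh\beta=1/\wh\theta$. By \eqref{eq:kms}, the conditional law multiplied by $\exp(\wh\beta\mc V)$ has zero distributional gradient. The conditional density is therefore proportional to $\exp(-\wh\beta\mc V)$.

For the variable $\zeta(0)$, this shows that $\wh{U'}=0$ and that $\wh U$ is the equilibrium mean of $U$ at $\wh\beta$. Hence $\wh P$ is the ergodic average of $\sum_\rho\partial_\rho V\otimes\rho$.

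\emph{Step 4: the equation of state.} Condition on $(\wh\theta,\wh F,\wh V,\wh P)$. These are shift invariant and are not affected by finite changes. The conditional law is thus stationary, and it retains the Gibbs property of Step 3.

Given the other increments, $y$ has on $B_{\ell'}$, $\ell'=\ell-2r$, the density $\exp(-\wh\beta V_\ell)/Z(y)$. Here $Z(y)$ is the integral in \eqref{eq:in}. Fix a matrix $A$, a number $b>0$, and neighbors $x_1\in B_{\ell'}$, $x_2\notin B_{\ell'}$. Put
\[
G=bV_{\ell'}(y+Ax)+bC_0\Gamma_{\ell',k}(y,\wh F)+\abs{y(x_1)-y(x_2)}^2 .
\]
Gibbs' inequality bounds the entropy of the conditional density by the mean of $G$ plus $\log\int\exp(-G)$. Taking expectations, we get
\[
\EE\bigl[\wh\beta V_\ell+\log Z(y)\bigr]\le\EE\,G+\log\int\exp(-G)\prod_{x\in B_{\ell'}}\ud y(x).
\]
Use \eqref{eq:in} on the left, and \eqref{eq:out} at $(\wh F+A,b)$ on the right. Take $k=\lfloor\delta\ell\rfloor$, divide by $\abs{B_\ell}$, and let $\ell\to\infty$ and then $\delta\to0$. By Lemma~\ref{lem:erg} and \eqref{eq:V},
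\[
\wh\beta\,\wh V-\phi(\wh F,\wh\beta)\le b\bigl(\wh V+\wh P:A+C\abs A^2\bigr)-\phi(\wh F+A,b).
\]
The right side is thus minimal at $(A,b)=(0,\wh\beta)$. At a point of differentiability this gives $\wh V=\partial_\beta\phi$ and $\wh\beta\wh P=\partial_F\phi$. Since $\wh E=\wh V+\wh U+\frac{d+m}2\wh\theta$, we obtain \eqref{eq:eos}.
\end{proof}

\section{Stability}\label{sec:stab}

Fix a classical solution satisfying Assumption~\ref{ass}, and densities satisfying \eqref{eq:apriori}. Macroscopic fields are evaluated at $(t,\veps x)$, or at $(t,\xi)$ under $Q$. The relative entropy is
\[
\mc H_n(t)=\frac1N\sum_x\EE\bigl[\beta(\sh-\mc E)-\beta v\cdot(p-v)-\beta P:(\nabla y-F)\bigr]+\int_{\TT^d}s-\frac{S(f_n)}N .
\]
Let $y_h$ and $p_h$ be the multilinear interpolants at time $nt$. Let $q_n(t,\xi)$ be $\veps y_h(n\xi)-Y(t,\xi)$ minus its mean, and put $\mc M_n(t)=\EE\norm{q_n(t)}^2$. Norms without subscript are those of $L^2(\TT^d)$.

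The largest entropy compatible with the ergodic averages is bounded by
\[
\sigma=\inf_{b,b'>0}\Bigl[b\Bigl(\wh E-\frac d2\wh\theta\Bigr)+\frac d2b'\wh\theta-\Phi(\wh F,b)+\frac d2\log\frac b{b'}\Bigr].
\]
Define
\[
\varrho=\beta\wh E-\Phi(\wh F,\beta)-\sigma,\qquad
\Delta=\abs{\wh v-v}^2+\abs{\wh F-F}^2+\varrho .
\]
The choices $(b,b')=(\beta,1/\wh\theta)$ and $(b,b')=(\beta/2,\beta/2)$ show that
\begin{equation}\label{eq:varrho}
\varrho\ge\frac d2\bigl(\beta\wh\theta-1-\log(\beta\wh\theta)\bigr)\ge0,\qquad
\wh\sh\le C(1+\Delta).
\end{equation}
If $\wh\theta=0$, then $\varrho=+\infty$.

\begin{theorem}[Stability]\label{thm:stab}
There are $c,K>0$ such that, for every $\varpi$ supported in $[0,t_0]$ and along any subsequence defining $Q$ and $\mathfrak d$,
\[
\liminf_{n\to\infty}\int(\mc H_n+K\mc M_n)\ud\varpi\ge c\Bigl(\mathfrak d+\int\Delta\ud Q\Bigr).
\]
\end{theorem}

The proof uses two lemmas.

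\begin{lemma}\label{lem:entropy}
We have $\limsup_n\int N^{-1}S(f_n)\ud\varpi\le\int\sigma\ud Q$.
\end{lemma}

\begin{proof}
We use the coordinates $(y,\zeta,p,w)$; the change from $z$ to $\zeta$ has unit Jacobian. For rational parameters $\mathbf a=(F',b,b',v',\delta)$ and $k=\lfloor\delta\ell\rfloor$, let
\begin{multline*}
G^{\mathbf a}_\ell=bV_\ell(y)+bC_0\Gamma_{\ell,k}(y,F')+\sum_{x\in B_\ell}\Bigl(bU(\zeta)+\frac b2\abs w^2+\frac{b'}2\abs{p-v'}^2\Bigr)\\
+\abs{B_\ell}\Bigl(-\Phi(F',b)+\frac d2\log\frac b{b'}+C_2\delta\Bigr).
\end{multline*}
By \eqref{eq:out}, there is a locally bounded $C_2=C_2(F',b)$ such that $\int\exp(-G_\ell^{\mathbf a})\le1$ for large $\ell$.

For small $\lambda>0$, let $G^0_\ell$ be $\lambda$ times the sum of the squares of $\zeta$, $p$, $w$ and of the nearest-neighbor increments of $y$ in $B_\ell$, plus $C\abs{B_\ell}\log(1/\lambda)$. With $C$ large, $\int\exp(-G^0_\ell)\le1$. Let $G_\ell$ be the minimum of $G_\ell^0$ and finitely many $G_\ell^{\mathbf a}$. Then $\int\exp(-G_\ell)$ is bounded in $\ell$.

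Place $\lfloor n/(2\ell+1)\rfloor^d$ disjoint translates of $B_\ell$ in the periodic lattice. Choose a spanning tree of the lattice that contains a spanning tree of each block, and use the increments of $y$ along it as coordinates. At most $CN(\abs{B_\ell}^{-1}+\ell/n)$ coordinates belong to no block.

Apply Gibbs' inequality $S(f)\le\EE G+\log\int\exp(-G)$ at each time. Take for $G$ the sum of $G_\ell$ over the blocks, plus $\lambda$ times the squares of the remaining coordinates. Average over translations and integrate against $\varpi$. Fatou's lemma applied to $G_\ell^0-G_\ell\ge0$ gives
\[
\limsup_n\int\frac{S(f_n)}N\ud\varpi\le\int\frac{G_\ell}{\abs{B_\ell}}\ud Q+C\lambda+o_\ell(1).
\]

By Lemma~\ref{lem:erg}, up to a term tending to zero in $L^1(Q)$, the quotient $G^{\mathbf a}_\ell/\abs{B_\ell}$ is at most
\begin{multline*}
g^{\mathbf a}=b\Bigl(\wh E-\frac d2\wh\theta\Bigr)+\frac{b'}2\bigl(d\wh\theta+\abs{\wh v-v'}^2\bigr)-\Phi(F',b)+\frac d2\log\frac b{b'}\\
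+C_2\delta+Cb\Bigl(\delta\,\wh{\abs{\nabla y-F'}^2}+\delta^{-2}\abs{\wh F-F'}^2\Bigr).
\end{multline*}
Letting $(F',v')\to(\wh F,\wh v)$ and then $\delta\to0$ shows that $\inf_{\mathbf a}g^{\mathbf a}\le\sigma$. Now let $\ell\to\infty$, increase the finite family to all rational parameters using monotone convergence, and let $\lambda\to0$.
\end{proof}

Put
\[
g_0(t,\xi,A)=\phi(F+A,\beta)-\phi(F,\beta)-\beta P:A .
\]

\begin{lemma}[G\aa rding inequality]\label{lem:garding}
There are $c_1,K>0$ such that $g=g_0-c_1\abs A^2$ is bounded below and has the following property. For all $R,\delta>0$ there is $L$ such that, for all $t$ and all $q\in H^1(\TT^d)$ with $\norm{\nabla q}\le R$,
\[
\int_{\TT^d}\min\{g(t,\xi,\nabla q),L\}\ud\xi\ge-K\norm q^2-\delta .
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:phi} and Assumption~\ref{ass}, we have $g_0\ge c\abs A^2-C$ and $\abs{g_0}\le C\abs A^2$. Moreover,
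\[
\abs{g_0(t,\xi,A)-g_0(t,\xi',A)}\le\omega(\abs{\xi-\xi'})\abs A^2
\]
for some modulus of continuity $\omega$.

First let $q$ be Lipschitz. Divide $\TT^d$ into cubes so small that $\omega\le c_0/4$ on each. In each cube, apply \eqref{eq:qc} at the center to $\chi q$, where the cutoff $\chi$ equals $1$ outside a boundary layer of relative volume $\delta'$. The layer contributes an error at most
\[
C\int_{\rm layer}\abs{\nabla q}^2+C_{\delta'}\int_{\rm cube}\abs q^2 .
\]
Sum over the cubes and average over translations of the grid. The first error becomes $C\delta'\norm{\nabla q}^2$. For small $\delta'$ and $c_1$ we obtain
\begin{equation}\label{eq:gard}
\int g(t,\xi,\nabla q)\ud\xi\ge-\tfrac12K\norm q^2 .
\end{equation}

For general $q$, let $\mc O_\lambda$ be the set where the maximal function of $\nabla q$ exceeds $\lambda$. By Lipschitz truncation \cite{AF}, there is a $C\lambda$-Lipschitz function $q_\lambda$ that agrees with $q$, together with its gradient, almost everywhere outside $\mc O_\lambda$.

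The maximal inequality gives $\sum_{i\ge1}4^i\abs{\mc O_{2^i}}\le CR^2$. Given $I$, some $\lambda\in\{2,4,\dots,2^I\}$ therefore has $\lambda^2\abs{\mc O_\lambda}\le CR^2/I$. The difference $q-q_\lambda$ has gradient bounded by $CR$ in $L^2$, and vanishes off $\mc O_\lambda$. By the Sobolev and H\"older inequalities, $\norm{q-q_\lambda}\to0$ as $I\to\infty$, uniformly in $q$. For $L=C4^I$,
\[
\int\min\{g(\nabla q),L\}\ge\int g(\nabla q_\lambda)-C\lambda^2\abs{\mc O_\lambda}.
\]
Apply \eqref{eq:gard} to $q_\lambda$ and take $I$ large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stab}]
We may assume that the integrals of $\mc H_n$ and of $\mc M_n$ have limits. Apply Fatou's lemma to $(\beta-\min\beta)\sh$, and use Lemma~\ref{lem:entropy}. Under $Q$, a local function multiplied by a function of $(t,\xi)$ may be replaced by its ergodic average. Since $s=\beta E-\Phi(F,\beta)$, this gives
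\begin{equation}\label{eq:Hlower}
\lim\int\mc H_n\ud\varpi\ge\mathfrak d\min\beta+\int\Bigl(\frac\beta2\abs{\wh v-v}^2+\varrho+g_0(t,\xi,\wh F-F)\Bigr)\ud Q .
\end{equation}

Let $q_n^\ell$ be the convolution of $q_n$ with the normalized indicator of $[-\veps\ell,\veps\ell]^d$. Then $\norm{q_n^\ell}\le\norm{q_n}$, and $\norm{\nabla q_n^\ell}>R$ with probability at most $C/R^2$. Up to an error tending to zero with $\veps$, the gradient $\nabla q_n^\ell$ is a local average of increments of $y$, minus $F$. Under $Q$, this average tends to $\wh F$ as $\ell\to\infty$.

Apply Lemma~\ref{lem:garding} to $q_n^\ell$. The function $\min\{g,L\}$ is bounded and continuous, so we may let $n\to\infty$ and then $\ell\to\infty$:
\[
\int g(t,\xi,\wh F-F)\ud Q\ge-K\lim\int\mc M_n\ud\varpi-C(\delta+R^{-2}).
\]
Let $\delta\to0$ and $R\to\infty$, and insert the result in \eqref{eq:Hlower}.
\end{proof}

\section{Convergence}\label{sec:conv}

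\begin{proof}[Proof of Theorem~\ref{thm:main}]
Definition~\ref{def:le} implies \eqref{eq:apriori} and $\mc H_n(0)\to0$. It also implies that $H/N$ is uniformly integrable and that $\nabla q_n(0)\rightharpoonup0$ in probability. Rellich's theorem then gives $\mc M_n(0)\to0$.

Reflections change neither $p(x)$ nor $\sh(x)$. Hence, for any periodic weights $J_x$,
\begin{align*}
\frac{\mathrm d}{\mathrm d\tau}\sum_xJ_x\,p(x)&=-\sum_{x,\rho}(J_{x+\rho}-J_x)\,\partial_\rho\mathsf V(x),\\
\frac{\mathrm d}{\mathrm d\tau}\sum_xJ_x\,\sh(x)&=-\sum_{x,\rho}(J_{x+\rho}-J_x)\,\partial_\rho\mathsf V(x)\cdot p(x+\rho).
\end{align*}
Also $\frac{\mathrm d}{\mathrm d\tau}\nabla y=\nabla p$. Both $S(f_n)$ and $\int s$ are constant in time. Fix $t\le t_0$ and let $\varpi$ be Lebesgue measure on $[0,t]$. Subtracting \eqref{eq:pde} from these balance laws, we find
\[
\mc H_n(t)-\mc H_n(0)=\int\mathsf r\ud Q_n+o(1),
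\]
where
\begin{multline*}
\mathsf r=\partial_t\beta\,(\sh-\mc E)-\partial_t(\beta v)\cdot(p-v)-\partial_t(\beta P):(\nabla y-F)\\
-\nabla\beta\cdot(\mathsf j-P^Tv)+\nabla(\beta v):(\mathsf P-P)+\dv(\beta P)\cdot(p-v).
\end{multline*}

Pass to a subsequence with a local limit. By \eqref{eq:defect},
\[
\limsup\int\mathsf r\ud Q_n\le C\mathfrak d+\int\wh{\mathsf r}\ud Q .
\]
Using $\wh{\mathsf j}=\wh P^T\wh v$ from Proposition~\ref{prop:cons}, and $\partial_tv=\dv P$, we obtain
\begin{multline*}
\wh{\mathsf r}=\partial_t\beta\,(\wh E-E)-\partial_t(\beta P):(\wh F-F)+\beta\,\partial_tF:(\wh P-P)\\
+\tfrac12\partial_t\beta\,\abs{\wh v-v}^2-(\wh v-v)\cdot(\wh P-P)\nabla\beta .
\end{multline*}

We claim that $\abs{\wh{\mathsf r}}\le C\Delta$. If $\Delta$ exceeds a fixed small constant, this follows from $\abs{\wh{\mathsf r}}\le C(1+\wh\sh)$ and \eqref{eq:varrho}. Otherwise \eqref{eq:varrho} shows that $F'=\wh F-F$ and $\beta'=1/\wh\theta-\beta$ are $O(\Delta^{1/2})$. Then \eqref{eq:eos} applies, and up to $O(\Delta)$,
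\[
\wh E-E=\Phi_{\beta F}:F'+\Phi_{\beta\beta}\beta',\qquad
\beta(\wh P-P)=\Phi_{FF}F'+(\Phi_{F\beta}-P)\beta' .
\]
Moreover $\partial_t(\beta P)=\Phi_{FF}\partial_tF+\Phi_{F\beta}\partial_t\beta$. The terms of $\wh{\mathsf r}$ that are linear in $F'$ cancel. Those linear in $\beta'$ add up to $(\partial_tE-P:\partial_tF)\beta'$, which vanishes by \eqref{eq:isentropic}. This proves the claim.

Next, $\mc M_n'=2\EE\int q_n\cdot(p_h(n\xi)-v)\ud\xi$. Replacing $q_n$ by $q_n^\ell$ costs $O(\veps\ell)$. Moving the convolution to the other factor, we get
\[
\mc M_n'\le\mc M_n+\EE\norm{(p_h(n\,\cdot)-v)^\ell}^2+O(\veps\ell).
\]
By Jensen's inequality, \eqref{eq:defect} applies to the second term with $\sum a_x$ bounded uniformly in $\ell$. As $n\to\infty$ and then $\ell\to\infty$, its time integral is therefore at most $C\mathfrak d+\int\abs{\wh v-v}^2\ud Q$.

Put $\mc L_n=\mc H_n+(K+1)\mc M_n$ and $\mc L(t)=\limsup_n\mc L_n(t)$. The functions $\mc L_n$ are bounded above uniformly. Theorem~\ref{thm:stab} with a point mass shows that $\mc L\ge0$. Choose the subsequence above so that it also realizes $\mc L(t)$. The preceding estimates and Theorem~\ref{thm:stab} give
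\[
\mc L(t)\le C\Bigl(\mathfrak d+\int\Delta\ud Q+\limsup\int_0^t\mc M_n\Bigr)\le C\int_0^t\mc L(t')\ud t' .
\]
By Gronwall's lemma, $\mc L=0$.

Finally, let $\varpi$ be the point mass at $t$. By Theorem~\ref{thm:stab}, every local limit has $\mathfrak d=0$ and $\Delta=0$. Thus $\wh F=F$, $\wh v=v$ and $\wh\theta=1/\beta$. Since $\varrho=0$, the function $b\mapsto b\wh E-\Phi(F,b)$ is minimal at $\beta$, so $\wh E=E$. Now \eqref{eq:defect} and the ergodic theorem give \eqref{eq:strong}. This implies the convergence of the empirical fields in Definition~\ref{def:le}. The condition on the entropy holds because $S(f_n)$ and $\int s$ are conserved.
\end{proof}

\begin{lemma}\label{lem:data}
For every classical solution satisfying Assumption~\ref{ass}, there are densities in local equilibrium with it at $t=0$.
\end{lemma}

\begin{proof}
Tile the lattice with translates of $B_\ell$, up to $O(\ell n^{d-1})$ sites, and put $y=nY(0,\veps x)+u$. On each block, sample $u$ independently from the measure defining $Z_\ell(F,\beta)$, with $(F,\beta)$ taken at the center of the block. On the remaining sites let $u$ be uniform in $[0,1]^d$. Let $\zeta$, $w$ and $p-v$ be independent, with densities proportional to $\exp(-\beta(U+\frac12\abs w^2+\frac12\abs{p-v}^2))$.

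Per site, a block has mean lattice energy $\partial_\beta\phi_\ell$ and entropy $\beta\partial_\beta\phi_\ell-\phi_\ell$. By concavity and Lemma~\ref{lem:phi}, $\partial_\beta\phi_\ell\to\partial_\beta\phi$ boundedly on the range of the profile. Taking $y$ modulo constants changes the entropy by $O(\ell^d)$ at most. The law of large numbers then gives the limits in Definition~\ref{def:le}, up to errors that tend to zero as $\ell\to\infty$. It remains to let $\ell$ grow slowly with $n$.
\end{proof}

\section{Crystals at low temperature}\label{sec:low}

For $n=2\ell+1$, let $Z_n^{\rm per}(F,\beta)$ be the integral of $\exp(-\beta\sum_xV(F\mc R+Du(x)))$ over $n$-periodic $u$ modulo constants.

\begin{lemma}\label{lem:per}
As $n\to\infty$, $-N^{-1}\log Z^{\rm per}_n\to\phi$.
\end{lemma}

\begin{proof}
Restricting $u$ to $\mc C_\ell$ gives $Z_n^{\rm per}\ge\exp(-C\ell^{d-1})Z_\ell$.

For the converse, let $u$ have the periodic Gibbs distribution, with its value at one site of the layer $\mc S=B_\ell\setminus B_{\ell-2r}$ uniform in $[0,1]^d$. The periodic free energy per site is concave in $\beta$ and locally bounded, uniformly in $n$. By translation invariance, $\EE\abs{Du(x)}^2\le C$ at every site. A spanning tree of $\mc S$ then shows that the entropy of $u|_{\mc S}$ is at most $C\ell^{d-1}$.

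For odd $k$, form a box $B_{\ell'}$ from $k^d$ translates of $B_\ell$ and an outer shell of width $2r$. On the translates, place copies of $u$ that are conditionally independent given $u|_{\mc S}$. Add independent uniform variables in $[0,1]^d$ on all their layers, and take uniform values on the shell.

The entropy of this field is at least its conditional entropy given $u|_{\mc S}$, namely $k^d(S(u)-S(u|_{\mc S}))$. A stencil that meets several translates lies in their layers, where the field is periodic up to the bounded added variables. Gibbs' inequality therefore gives
\[
-\log Z_{\ell'}\le k^d\bigl(-\log Z_n^{\rm per}+C\ell^{d-1}\bigr)+C_\ell k^{d-1}.
\]
Let $k\to\infty$ and then $\ell\to\infty$.
\end{proof}

We use the following result. It is stated in the source in terms of iterated differences, which are related to $Du$ by a linear change of variables.

\begin{theorem}[Adams, Buchholz, Koteck\'y and M\"uller {\cite[Chapter 2]{ABKM}}]\label{thm:abkm}
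Let $\mc Q$ be a positive definite quadratic form on $(\RR^d)^{\mc R}$, and let $0<\kappa<1$. Let $\mathbf E$ be the Banach space of $C^3$ functions with norm
\[
\norm{\mc K}_{\mathbf E}=\sup_g\sum_{\abs\gamma\le3}\abs{\partial^\gamma\mc K(g)}\exp\bigl(-\tfrac12(1-\kappa)\mc Q(g)\bigr).
\]
Let $\mu_n$ be the Gaussian measure on $n$-periodic fields of mean zero with density proportional to $\exp(-\frac12\sum_x\mc Q(Du(x)))$. There are an odd integer $L\ge3$ and a ball around $0$ in $\mathbf E$ on which the functions
\[
\mc K\mapsto-N^{-1}\log\int\prod_x\bigl(1+\mc K(Du(x))\bigr)\ud\mu_n,\qquad n=L,L^2,\dots,
\]
are $C^\infty$, with each derivative bounded uniformly in $n$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:low}]
Let $\mathfrak n(A)=\frac12((\tr A)^2-\tr A^2)$, which is a null Lagrangian. If $A=R-\Id$ with $R\in SO(d)$, then $A_{\rm sym}=-\frac12A^TA$. The nonzero eigenvalues of this matrix are negative and have even multiplicity. Hence
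\[
\mathfrak n(A)=\tfrac12\abs A^2+\tfrac12(\tr A_{\rm sym})^2-\abs{A_{\rm sym}}^2\ge\tfrac12\abs A^2 .
\]
For a stencil $g$, let $\mathsf N(g)=\int_{[0,1]^d}\mathfrak n(\nabla g_h)$, where $g_h$ is the multilinear interpolant with value $0$ at the origin. For periodic $u$ we have $\sum_x\mathsf N(A\mc R+Du)=N\mathfrak n(A)$.

Write $g=(R-\Id)\mc R+g'$, with $\abs{g'}=\dist(\mc R+g,SO(d)\mc R)$. Then $\mathsf N(g)\ge\frac14\abs{R-\Id}^2-C\abs{g'}^2$. For small $\lambda>0$ there is thus $\omega>0$ such that
\[
\tilde V(g):=V(\mc R+g)-V(\mc R)+\lambda\mathsf N(g)\ge\omega\abs g^2 .
\]
By Lemma~\ref{lem:per}, the function
\[
\tilde\phi(A,\beta)=\phi(\Id+A,\beta)-\beta V(\mc R)+\beta\lambda\mathfrak n(A)-\tfrac d2\log\beta
\]
is the periodic free energy of $\tilde V$, minus $\frac d2\log\beta$. A Gaussian integration gives
\begin{equation}\label{eq:global}
\tilde\phi(A,\beta)\ge\omega\beta\abs A^2-C\qquad\text{for all }A .
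\end{equation}

Let $\mc Q(g)=D^2\tilde V(0)[g,g]$ and $\vartheta=\beta^{-1/2}$. Put $\mc K=\exp(-\Theta)-1$, where
\[
\Theta(g;A,\vartheta)=\int_0^1(1-t)\bigl(D^2\tilde V(A\mc R+t\vartheta g)-D^2\tilde V(0)\bigr)[g,g]\ud t .
\]
All derivatives of $\Theta$ in $(g,A,\vartheta)$ are polynomially bounded in $g$. The sum $\frac12\mc Q+\Theta$ is $\beta$ times the first-order Taylor remainder of $\tilde V$ at $A\mc R$, with increment $\vartheta g$. For small $A$ it is at least $\frac\omega2\abs g^2$. This follows from the convexity of $\tilde V$ near $0$ when $\vartheta g$ is small, and from $\tilde V\ge\omega\abs\cdot^2$ otherwise.

Choose $\kappa$ with $\kappa\mc Q\le\frac\omega2\abs\cdot^2$. Then $(A,\vartheta)\mapsto\mc K\in\mathbf E$ is smooth near $(0,0)$ and vanishes at that point. Rescale $u$ by $\vartheta$ in the periodic partition function; the linear Taylor terms sum to zero. Theorem~\ref{thm:abkm} and the Arzel\`a-Ascoli theorem give
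\begin{equation}\label{eq:local}
\tilde\phi(A,\beta)=\beta\tilde V(A\mc R)+\psi(A,\beta^{-1/2}),
\end{equation}
where $\psi$ is smooth near $(0,0)$ with bounded derivatives. This proves the smoothness of $\phi$ and the estimate for $P$ near $F=\Id$.

By \eqref{eq:local}, for large $\beta$ the Hessian of $\tilde\phi$ in $A$ is at least $\omega\beta$ on a fixed ball $\abs A\le\delta_1$. If $\abs A\le\delta_0\le\delta_1$, the tangent plane at $A$ is at most $C+C(1+\beta\delta_0)\abs{A'}$ at any point $A'$ outside this ball. Compare this with \eqref{eq:global}. For small $\delta_0$ and large $\beta$ we obtain, for all $A'$,
\[
\tilde\phi(A',\beta)\ge\tilde\phi(A,\beta)+\partial_A\tilde\phi(A,\beta):(A'-A)+c\beta\abs{A'-A}^2 .
\]
Since $\mathfrak n$ is a null Lagrangian, \eqref{eq:qc} follows at $F=\Id+A$. Finally, Lemma~\ref{lem:per} shows that $\phi(RF,\beta)=\phi(F,\beta)$ for $R\in SO(d)$. This extends all the conclusions to a neighborhood of $SO(d)$.
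\end{proof}

\begin{thebibliography}{99}
\bibitem{AF} E. Acerbi and N. Fusco, \emph{Semicontinuity problems in the calculus of variations}, Arch. Ration. Mech. Anal. 86 (1984).
\bibitem{ABKM} S. Adams, S. Buchholz, R. Koteck\'y and S. M\"uller, \emph{Cauchy-Born rule from microscopic models with non-convex potentials}, arXiv:1910.13564.
\bibitem{AK} D. V. Anosov and A. B. Katok, \emph{New examples in smooth ergodic theory. Ergodic diffeomorphisms}, Trans. Moscow Math. Soc. 23 (1970).
\bibitem{BHO} C. Bernardin, F. Huveneers and S. Olla, \emph{Hydrodynamic limit for a disordered harmonic chain}, Comm. Math. Phys. 365 (2019).
\bibitem{BDS} C. Boldrighini, R. L. Dobrushin and Yu. M. Sukhov, \emph{One-dimensional hard rod caricature of hydrodynamics}, J. Stat. Phys. 31 (1983).
\bibitem{Braun} J. Braun, \emph{Connecting atomistic and continuous models of elastodynamics}, Arch. Ration. Mech. Anal. 224 (2017).
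\bibitem{EO} N. Braxmeier-Even and S. Olla, \emph{Hydrodynamic limit for a Hamiltonian system with boundary conditions and conservative noise}, Arch. Ration. Mech. Anal. 213 (2014); arXiv:1009.2175.
\bibitem{CDKM} S. Conti, G. Dolzmann, B. Kirchheim and S. M\"uller, \emph{Sufficient conditions for the validity of the Cauchy-Born rule close to $SO(n)$}, J. Eur. Math. Soc. 8 (2006).
\bibitem{Daf} C. M. Dafermos, \emph{Quasilinear hyperbolic systems with involutions}, Arch. Ration. Mech. Anal. 94 (1986).
\bibitem{DHM} Y. Deng, Z. Hani and X. Ma, \emph{Hilbert's sixth problem: derivation of fluid equations via Boltzmann's kinetic theory}, arXiv:2503.01800.
\bibitem{EM} W. E and P. Ming, \emph{Cauchy-Born rule and the stability of crystalline solids: dynamic problems}, Acta Math. Appl. Sin. Engl. Ser. 23 (2007).
\bibitem{FFL} J. Fritz, T. Funaki and J. L. Lebowitz, \emph{Stationary states of random Hamiltonian systems}, Probab. Theory Related Fields 99 (1994).
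\bibitem{GKV} M. Galanopoulou, K. Koumatos and A. Vikelis, \emph{Weak-strong uniqueness for measure-valued solutions to the equations of quasiconvex adiabatic thermoelasticity}, arXiv:2109.15151.
\bibitem{Gal} G. Gallavotti, \emph{Divergences and the approach to equilibrium in the Lorentz and the wind-tree models}, Phys. Rev. 185 (1969).
\bibitem{HKM} T. J. R. Hughes, T. Kato and J. E. Marsden, \emph{Well-posed quasi-linear second-order hyperbolic systems with applications to nonlinear elastodynamics and general relativity}, Arch. Ration. Mech. Anal. 63 (1977).
\bibitem{KOV} C. Kipnis, S. Olla and S. R. S. Varadhan, \emph{Hydrodynamics and large deviation for simple exclusion processes}, Comm. Pure Appl. Math. 42 (1989).
\bibitem{KL} R. Koteck\'y and S. Luckhaus, \emph{Nonlinear elastic free energies and gradient Young-Gibbs measures}, Comm. Math. Phys. 326 (2014).
\bibitem{KS} K. Koumatos and S. Spirito, \emph{Quasiconvex elastodynamics: weak-strong uniqueness for measure-valued solutions}, Comm. Pure Appl. Math. 72 (2019).
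\bibitem{LiE} X. Li and W. E, \emph{Multiscale modeling of the dynamics of solids at finite temperature}, J. Mech. Phys. Solids 53 (2005).
\bibitem{LOSV} X. H. Li, C. Ortner, A. V. Shapeev and B. Van Koten, \emph{Analysis of blended atomistic/continuum hybrid methods}, Numer. Math. 134 (2016).
\bibitem{LM} J. Lu and P. Ming, \emph{Convergence of a force-based hybrid method in three dimensions}, Comm. Pure Appl. Math. 66 (2013).
\bibitem{LM2} J. Lu and P. Ming, \emph{Stability of a force-based hybrid method with planar sharp interface}, SIAM J. Numer. Anal. 52 (2014).
\bibitem{LZ} T. J. Lyons and W. A. Zheng, \emph{A crossing estimate for the canonical process on a Dirichlet space and a tightness result}, Ast\'erisque 157--158 (1988).
\bibitem{Morrey} C. B. Morrey, \emph{On the derivation of the equations of hydrodynamics from statistical mechanics}, Comm. Pure Appl. Math. 8 (1955).
\bibitem{OVY} S. Olla, S. R. S. Varadhan and H.-T. Yau, \emph{Hydrodynamical limit for a Hamiltonian system with weak noise}, Comm. Math. Phys. 155 (1993).
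\bibitem{OT} C. Ortner and F. Theil, \emph{Justification of the Cauchy-Born approximation of elastodynamics}, Arch. Ration. Mech. Anal. 207 (2013).
\bibitem{OU} J. C. Oxtoby and S. M. Ulam, \emph{Measure-preserving homeomorphisms and metrical transitivity}, Ann. of Math. 42 (1941).
\bibitem{TLKDM} E. B. Tadmor, F. Legoll, W. K. Kim, L. M. Dupuy and R. E. Miller, \emph{Finite-temperature quasi-continuum}, Appl. Mech. Rev. 65 (2013).
\bibitem{Yau} H.-T. Yau, \emph{Relative entropy and hydrodynamics of Ginzburg-Landau models}, Lett. Math. Phys. 22 (1991).
\end{thebibliography}

\end{document}
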